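# Groups satisfying a law have cost one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countably infinite group satisfying a nontrivial law has cost 1, and hence vanishing first ℓ²-Betti number. In particular, no group of bounded exponent has cost greater than 1, which answers a question of Donoso-Echenique and Silva. We also prove Nikolov's conjecture that finitely generated residually finite groups with a law have zero rank gradient. Finally, we show that random elements of a profinite group of positive rank gradient generate a free group.

## 1. Introduction

A *law* of a group $G$ is a nontrivial reduced word $w(y_1,\dots,y_k)$ that vanishes on $G^k$. The *cost* of a countable group is the infimum of the costs of its free probability measure preserving (p.m.p.) actions; see Section 3. The group has *fixed price one* if all these actions have cost 1.

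### Previous results

Feldkamp and Kionke [FK] proved that $\beta_1^{(2)}(G)\le 2p-2$ for groups of prime exponent $p$. They also proved that $\beta_1^{(2)}$ vanishes for free Burnside groups of large prime exponent.

Donoso-Echenique and Silva [DS] proved cost 1 for free Burnside groups of rank at least 2 and odd exponent $n\ge665$. They did the same for $H/H^n$, where $H$ is non-elementary torsion-free hyperbolic and $n$ is large and odd. Their proof needs finite centralizers and infinite proper subgroups. For Tarski monsters of exponent $p$ they obtain the upper bound $2-2/p$. They ask whether a countable group of bounded exponent can have cost greater than 1 [DS, Question 1.6].

Nikolov [Ni] proved that a finitely generated profinite group of positive rank gradient satisfies no law. He conjectured the stronger statement for abstract residually finite groups [Ni, Conjecture 1]. He also asked whether a profinite group of positive rank gradient contains a nonabelian free subgroup [Ni, Question 2], and proved this for pro-$p$ groups. Whether random elements of such a pro-$p$ group generate a free group is [KOTVW, Problem 4.10].

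### New results

We settle all four problems.

**Theorem A.** *Every countably infinite group that satisfies a law has cost 1.*

This covers all infinite countable groups of bounded exponent, including Tarski monsters. Gaboriau's inequality $\beta_1^{(2)}(G)\le\operatorname{cost}(G)-1$ for infinite groups [G2] gives $\beta_1^{(2)}(G)=0$ for every countable group with a law.

**Theorem B.** *Let $G$ be a countably infinite group that satisfies a law.*

1. *For every free p.m.p. action of $G$ on $X$ and every infinite subgroup $A$, we have $\operatorname{cost}(G,X)\le\operatorname{cost}(A,X)$.*
2. *If $G$ has an element of infinite order, or finite subgroups of unbounded order, then $G$ has fixed price one.*

We do not decide fixed price for the remaining groups, namely torsion groups whose finite subgroups have bounded order. These include free Burnside groups of large odd exponent.

Write $d(G)$ for the minimal number of generators. A descending chain $(G_j)$ of finite-index subgroups is *Farber* if, for each $g\ne1$, the proportion of cosets of $G_j$ fixed by $g$ tends to 0. Normal chains with trivial intersection are Farber. The *rank gradient* is
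$$\operatorname{RG}(G,(G_j))=\lim_j\frac{d(G_j)-1}{[G:G_j]}.$$
The limit exists by Schreier's inequality.

**Theorem C.** *An infinite finitely generated group that satisfies a law has rank gradient 0 along every Farber chain.*

For a finitely generated profinite group, $d$ counts topological generators, and $\operatorname{RG}(G)$ is the infimum of $(d(U)-1)/[G:U]$ over open subgroups $U$.

**Theorem D.** *Let $G$ be a finitely generated profinite group with $\operatorname{RG}(G)>0$. For every nontrivial word $w$, the solutions of $w=1$ have Haar measure zero. Consequently, an infinite sequence of independent Haar-random elements is almost surely a basis of a dense free subgroup.*

### Method

The starting point is Shusterman's treatment of verbal subgroups [Sh, Lemma 3.3 and Theorem 5.4]. He turns nontrivial words into basis elements by passing to a deep finite-index subgroup, and combines this with a Schreier rank count. We observe that a law supplies a fixed positive *proportion* of a basis, because each of many disjoint short cycles makes one edge redundant. This proves Theorem C.

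The other theorems use a measurable form of the same observation: many disjoint short detours make an edge almost free of cost. Disjoint cycles coming from torsion relations appear in [FK] and [DS]. The latter paper adds sparse random edges along them, and so compares the cost of a group with that of its infinite subgroups, assuming bounded exponent and finite centralizers. We also use Bowditch's notion of a fine graph [Bo] and, following Hutchcroft and Pete [HP], sparse almost invariant sets. Lemma 6.1 is the step that removes the need for any infinite proper subgroup.

## 2. The rank count

Every finitely generated free group embeds in $F_2$, so a group with a law has a law in two variables.

**Lemma 2.1.** *Let $H=\langle s_1,\dots,s_d\rangle$ satisfy a two-variable law $w$ of length $\ell$. For every Farber chain $(H_j)$,*
$$\operatorname{RG}(H,(H_j))\le d-1-\frac{\lfloor d/2\rfloor}{\ell^2}.$$

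*Proof.* The Schreier graph $\Lambda_j$ of $H_j$ has $N=[H:H_j]$ vertices and $dN$ edges. Reading labels gives a surjection from the free group $\pi_1(\Lambda_j)$, of rank $1+(d-1)N$, onto $H_j$.

For $1\le t\le\lfloor d/2\rfloor$, let $u_t$ be a shortest nonempty subword of the formal word $w(s_{2t-1},s_{2t})$ that equals 1 in $H$. No proper nonempty subword of $u_t$ equals 1. By the Farber condition, the closed path labelled $u_t$ is an embedded cycle for all but $o(N)$ starting vertices.

Each edge lies on at most $\ell$ of these based paths, so each path shares an edge with at most $\ell^2$ of them, itself included. We can therefore greedily choose $(N-o(N))/\ell^2$ pairwise edge-disjoint cycles. Cycles for different $t$ use different generators and are also edge-disjoint.

Delete one edge from each chosen cycle. The remaining graph is connected. A basis of its fundamental group, together with the chosen cycles joined to the base point inside it, is a basis of $\pi_1(\Lambda_j)$. The chosen cycles map to 1 in $H_j$. Hence
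$$d(H_j)\le1+(d-1)N-\lfloor d/2\rfloor\,\frac{N-o(N)}{\ell^2}.\qquad\square$$

**Proof of Theorem C.** Put $\rho=\operatorname{RG}(G,(G_j))\ge0$, $d_i=d(G_i)$ and $N_i=[G:G_i]$. Since $G$ is infinite, $N_i\to\infty$, and so $d_i/N_i\to\rho$. The chain $(G_j)_{j\ge i}$ is Farber in $G_i$ and has rank gradient $\rho N_i$ there. Lemma 2.1 gives
$$\rho N_i\le d_i-1-\lfloor d_i/2\rfloor/\ell^2.$$
Divide by $N_i$ and let $i\to\infty$. We obtain $\rho\le\rho-\rho/(2\ell^2)$, so $\rho=0$. $\square$

## 3. Graphings and routes

Let $G$ act on the right, freely and preserving the measure, on a standard probability space $(X,\mu)$. Either $G$ is countable, or $G$ is a compact metrizable group acting on itself with Haar measure. We ignore null sets.

A *graphing* is a countable family of pairs $(D,g)$, called *pieces*, with $D\subseteq X$ Borel and $g\in G$. Its edges join $v$ to $vg$ for $v\in D$. Its *cost* is the sum of the numbers $\mu(D)$.

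For a countable subgroup $A$, let $\mathcal R_A$ be its orbit relation. Then $\operatorname{cost}(A,X)$ is the infimum of the costs of graphings generating $\mathcal R_A$. It is at least 1 if $A$ is infinite, and at most 1 if $A$ is cyclic or locally finite [G1].

Fix *labels* $x_1,\dots,x_k\in G$. A *route* is a finite sequence $u_0,\dots,u_m$ in $G$ in which some steps carry a *mark* $(u,i)\in G\times\{1,\dots,k\}$. A step marked $(u,i)$ must go from $u$ to $ux_i$ or from $ux_i$ to $u$. The *increment* of the $j$-th step is $u_{j-1}^{-1}u_j$.

Routes are *disjoint* if they share no mark. Given a Borel equivalence relation $\mathcal S$ on $X$, a route is *open at $v$* if $(vu_{j-1},vu_j)\in\mathcal S$ for every unmarked step.

Put
$$\sigma_{k,L}(K)=\min_{0\le p\le1}\left(kp+(1-p^L)^K\right).$$
For fixed $k$ and $L$, this tends to 0 as $K\to\infty$.

**Lemma 3.1.**

(a) *If $Q\subseteq G$ is finite and contains 1, then some Borel set $W$ with $\mu(W)\le\sigma_{1,1}(|Q|)$ meets $vQ$ for every $v$.*

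(b) *Fix a finite family of routes between 1 and $g$, each with at most $L$ marked steps. Suppose that at each point of a Borel set $E$, at least $K$ pairwise disjoint members of the family are open. Then there is a graphing of cost at most $\sigma_{k,L}(K)$ which, together with $\mathcal S$, connects $v$ to $vg$ for all $v\in E$.*

*Proof.* Borel graphs of bounded degree have finite Borel colourings [KST]. So for every finite $Q\subseteq G$, freeness gives a finite Borel partition of $X$ in which the points $vu$, $u\in Q$, always lie in different parts.

For (a), select each part independently with probability $p$. Let $W$ be the union of the selected parts and the set of $v$ for which $vQ$ misses them. The expected measure of $W$ is at most $p+(1-p)^{|Q|}$.

For (b), let $Q$ contain all vertices of the routes. Independently for each part $P$ and each $i$, select the piece $(P,x_i)$ with probability $p$. Call a mark $(u,i)$ *present at $v$* if the $i$-th piece on the part containing $vu$ is selected. For fixed $v$, distinct marks are present independently.

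For $v\in E$, the probability that no open route has all its marks present is therefore at most $(1-p^L)^K$. Add the edge from $v$ to $vg$ at all such points. The resulting graphing has the required property, and its expected cost is at most $kp+(1-p^L)^K$.

In both cases, take the optimal $p$ and an outcome no worse than the expectation. $\square$

## 4. Cost relative to a large subgroup

Let $A_1,A_2,\dots$ be countable subgroups of $G$ with $|A_m|\to\infty$. They may be infinite, and they may all be equal.

For $g\in G$, let $|g|_m$ be the infimum of the costs of graphings which, together with $\mathcal R_{A_m}$, connect $v$ to $vg$ for almost every $v$. Then
$$|g^{-1}|_m=|g|_m\le1,\qquad |gh|_m\le|g|_m+|h|_m,\qquad |a|_m=0\quad(a\in A_m).$$

**Proposition 4.1.** *Let $w(y_1,\dots,y_k)$ be a nontrivial reduced word. Suppose that either*

(i) *$w$ is a law of $G$, or*

(ii) *$G$ is compact and $w$ vanishes on a subset of $G^k$ of positive Haar measure.*

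*Then $|g|_m\to0$ for every $g\in G$.*

*Proof.* Fix an arbitrary nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Let $G^*$ be the ultrapower of the abstract group $G$. The set
$$H=\{(g_m)\in G^*:\lim\nolimits_{\mathcal U}|g_m|_m=0\}$$
is a subgroup. It contains the ultraproduct of the $A_m$, so it is infinite. It suffices to prove $H=G^*$. Suppose otherwise.

For any $x_1,\dots,x_k\in G^*\setminus H$, define a multigraph $\Lambda$ with vertex set $G^*/H$. For each $u\in G^*$ and each $i$, it has an edge $(u,i)$ from $uH$ to $ux_iH$. Call $u$ and $ux_i$ the *feet* of this edge at its two endpoints. There are no loops, and $G^*$ acts on the left with $k$ orbits of edges.

**Step 1.** *Distinct vertices are not joined by infinitely many pairwise edge-disjoint paths of bounded length.*

By translation, suppose that $H$ and $gH$ are joined by infinitely many such paths, of length at most $L$. Choose $K$ of them. Listing the feet along each path gives $K$ disjoint routes from 1 to $g$ in $G^*$. Their unmarked increments form a finite set $J\subseteq H$.

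For $\mathcal U$-almost all $m$, the $m$-th coordinates are $K$ disjoint routes from 1 to $g_m$ in $G$. At cost at most $\sum_{h\in J}|h_m|_m+1/m$, we can enlarge $\mathcal R_{A_m}$ so that all these routes are open almost everywhere. Lemma 3.1(b) gives
$$\lim\nolimits_{\mathcal U}|g_m|_m\le\sigma_{k,L}(K).$$
Since $K$ is arbitrary, $g\in H$, so the vertices coincide.

**Step 2.** *For each $L$, any two vertices are joined by only finitely many embedded paths of length at most $L$.*

We use induction on $L$. The cases $L=0$ and equal endpoints are trivial. By Step 1, a maximal edge-disjoint family of such paths is finite. If there were infinitely many paths, then some edge would lie on infinitely many of them, traversed in the same direction. Removing it splits each of these paths into two shorter embedded paths with fixed endpoints. This contradicts the induction hypothesis.

Let $\ell$ be the length of $w$. It follows that each edge lies on only finitely many embedded cycles of length at most $\ell$. So there are finitely many such cycles up to translation.

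When a walk arrives at a vertex by a foot $u$ and leaves by a foot $u'$, call $u^{-1}u'\in H$ its *angle* there. Angles are invariant under translation. Hence there is a finite set $\Omega\subseteq H$ containing 1 and all angles of embedded cycles of length at most $\ell$.

**Step 3.** *Let $p_i,q_i\in H$ and $y_i=p_i^{-1}x_iq_i$. If $w(y_1,\dots,y_k)=1$, then $ab^{-1}\in\Omega$ for two entries $a,b$ in different positions of $(p_1,q_1,\dots,p_k,q_k)$.*

Let $t_j$ be the value of the prefix of $w$ of length $j$. If the $j$-th letter is $y_i$, there is an edge from $t_{j-1}H$ to $t_jH$ with feet $t_{j-1}p_i^{-1}$ and $t_jq_i^{-1}$. If the letter is $y_i^{-1}$, there is one with feet $t_{j-1}q_i^{-1}$ and $t_jp_i^{-1}$. These edges form a closed walk.

For $0<j<\ell$, the angle at $t_jH$ has the form $ab^{-1}$ with $a,b$ entries of the tuple. Their positions differ because $w$ is reduced.

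A shortest nonempty closed subwalk has length at least 2, since there are no loops. It is either an embedded cycle or an edge followed by its reverse. In both cases, the angle between its first two edges lies in $\Omega$. This proves Step 3.

Now choose finite sets $B_m\subseteq A_m$ with $|B_m|\to\infty$. For $z\in G^k$, let $\theta_m(z)$ be the proportion of tuples $(p_1,q_1,\dots,p_k,q_k)\in B_m^{2k}$ satisfying
$$w(p_1^{-1}z_1q_1,\dots,p_k^{-1}z_kq_k)=1.$$
By Step 3 and Łoś's theorem, $\theta_m(x_{1,m},\dots,x_{k,m})\le4k^2|\Omega|/|B_m|$ for $\mathcal U$-almost all $m$. Thus
$$\lim\nolimits_{\mathcal U}\theta_m(x_{1,m},\dots,x_{k,m})=0\quad\text{whenever }x_1,\dots,x_k\notin H.\tag{1}$$
In case (i), $\theta_m$ is identically 1, and we have a contradiction.

**Step 4.** *Case (ii).*

First, $H$ has infinite index. Otherwise $H\cap x_1Hx_1^{-1}$ is infinite. Its elements $u$ give infinitely many edges $(u,1)$ from $H$ to $x_1H$, contrary to Step 1.

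Next, if Borel sets $Z_m\subseteq G$ all have measure at least $c>0$, then their ultraproduct is not contained in $H$. Otherwise it would have more than $1/c$ pairwise disjoint left translates, and so would $Z_m$ for $\mathcal U$-almost all $m$.

By two-sided invariance of Haar measure, each $\theta_m$ has mean $\kappa$, where $\kappa>0$ is the measure of the solution set of $w=1$. We fix the coordinates one at a time. Suppose that, for every $m$, the mean of $\theta_m$ over the coordinates not yet fixed is at least $c$. The values of the next coordinate that keep this mean at least $c/2$ form a set $Z_m$ of measure at least $c/2$. Choose the next $x_i$ in the ultraproduct of these sets and outside $H$.

After $k$ steps we have $\theta_m(x_{1,m},\dots,x_{k,m})\ge\kappa/2^k$, contradicting (1). $\square$

**Proof of Theorem B.** Let $A$ be infinite, and apply Proposition 4.1 with $A_m=A$. Enumerate $G$, and connect $v$ to $vg$ for the $i$-th element $g$ at cost at most $\varepsilon2^{-i}$. This shows:

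(∗) *For every $\varepsilon>0$, some graphing of cost at most $\varepsilon$ generates $\mathcal R_G$ together with $\mathcal R_A$.*

Part 1 follows. So does part 2 when $G$ has an infinite cyclic subgroup. Part 2 is known when $G$ is locally finite.

In the remaining case, choose finite subgroups $A_m$ with $|A_m|\to\infty$, and a finite set $S$ generating an infinite subgroup $A$. By Proposition 4.1, $\sum_{s\in S}|s|_m\to0$. Hence there are graphings of cost at most $1+o(1)$ whose generated relations contain $\mathcal R_A$. Now apply (∗). $\square$

## 5. Proof of Theorem D

Positive rank gradient forces $G$ to be infinite. Suppose that a nontrivial word vanishes with positive probability. Let $S$ be a finite set generating a dense subgroup $\Gamma$.

Suppose first that $G$ has finite exponent. Take a chain of open normal subgroups $G_j$ with trivial intersection. Then $d(G_j)\le d(\Gamma\cap G_j)$ and $[G:G_j]=[\Gamma:\Gamma\cap G_j]$. Theorem C applied to $\Gamma$ contradicts $\operatorname{RG}(G)>0$.

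Otherwise $G$ has abstract cyclic subgroups $A_m$ with $|A_m|\to\infty$. Fix $\varepsilon>0$. Proposition 4.1(ii) gives a graphing on $X=G$, of cost at most $1+\varepsilon$, that connects $v$ to $vs$ for all $s\in S$ and almost all $v$. We convert it into a rank bound, following Abért and Nikolov [AN].

There are countably many words in the pieces of the graphing and their inverses. Each is defined on a finite intersection of translates of domains. For each $s\in S$, finitely many such words, each with label product $s$, are together defined outside a set of measure at most $\varepsilon$.

Keep only the finitely many pieces used in these words. Approximate their domains by clopen sets, so closely that the cost is at most $1+2\varepsilon$ and each exceptional set has measure at most $2\varepsilon$. The exceptional sets are now clopen. Add the edges from $v$ to $vs$ on them. We obtain a finite graphing with clopen domains that connects every $v$ to every $vs$. Its cost $c$ satisfies
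$$c\le1+2\varepsilon+2\varepsilon|S|.$$

Choose an open normal subgroup $U$, of index $N$, such that all domains are unions of $U$-cosets. The quotient of the graphing by left multiplication by $U$ is a connected labelled graph with $N$ vertices and $cN$ edges. Reading labels maps its fundamental group into $U$.

The image contains the dense subgroup $\Gamma\cap U$, because the graphing connects 1 to every element of $\Gamma$. Hence $d(U)-1\le(c-1)N$. Letting $\varepsilon\to0$ contradicts $\operatorname{RG}(G)>0$.

The last assertion of the theorem follows because there are only countably many words, and a Haar-random sequence is almost surely dense. $\square$

## 6. Proof of Theorem A

### 6.1. Boundedly many labels suffice

It is essential that the bound $T$ below does not depend on the sets $E_x$.

**Lemma 6.1.** *Let $G$ be an infinite group with a finite generating set $S$, and let $0<\kappa,\varepsilon<1$. There is an integer $T=T(\kappa,\varepsilon,|S|)$ with the following property.*

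*Let $G$ act freely and ergodically on $(X,\mu)$, preserving $\mu$. For each $x\in G$, let $E_x$ be a Borel set with $\mu(E_x)\ge\kappa$. Then there are a set $F\subseteq G$ with $|F|\le T$ and a graphing of cost at most $1+\varepsilon$ which, together with $\{(E_x,x):x\in F\}$, generates $\mathcal R_G$.*

*Proof.* Write $\mathcal S_F$ for the relation generated by $\{(E_x,x):x\in F\}$.

**Step 1: almost invariant lists.** We claim that for every integer $q$ and every $\eta>0$ there is $T_0=T_0(q,\eta,\kappa)$ with the following property. For every nonempty $Q\subseteq G$ with $|Q|\le q$, there are a set $F$ with $|F|\le T_0$ and a Borel assignment of sets $\mathcal L(v)$ of $\mathcal S_F$-classes in the orbit of $v$, such that
$$|\mathcal L(v)|\le4/\kappa,\qquad\mu\{v:\mathcal L(v)\ne\emptyset\}\ge\kappa/2,\tag{2}$$
$$\mu\{v:\mathcal L(vg)\ne\mathcal L(v)\text{ for some }g\in Q\}\le\eta.\tag{3}$$

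Choose an integer $\tau$ with $32\kappa^{-2}q\sqrt{4q/\tau}\le\eta$. Put
$$\lambda=\frac12\delta_1+\frac1{4|Q|}\sum_{g\in Q}(\delta_g+\delta_{g^{-1}}),\qquad F=\operatorname{supp}\lambda^{*2\tau},\qquad T_0=(2q+1)^{2\tau}.$$
Write $[v]$ for the $\mathcal S_F$-class of $v$. Define a probability vector on the classes in the orbit of $v$ by
$$f_v=\sum_h\lambda^{*\tau}(h)\,\delta_{[vh]}.$$

The function $\phi(g)=\mu\{v:[vg]=[v]\}$ is positive definite, since
$$\phi(g^{-1}h)=\int\langle\delta_{[vg]},\delta_{[vh]}\rangle\,d\mu(v).$$
So there are a unitary representation $\pi$ and a unit vector $\xi$ with $\langle\pi(g)\xi,\pi(h)\xi\rangle=\phi(g^{-1}h)$. The operator $P=\sum_g\lambda(g)\pi(g)$ satisfies $0\le P\le1$. Since $\phi\ge\kappa$ on $F$,
$$\int\|f_v\|_2^2\,d\mu=\|P^\tau\xi\|^2=\sum_x\lambda^{*2\tau}(x)\phi(x)\ge\kappa.\tag{4}$$
By the spectral theorem,
$$\sum_g\lambda(g)\|\pi(g)P^\tau\xi-P^\tau\xi\|^2=2\langle(1-P)P^{2\tau}\xi,\xi\rangle\le1/\tau.$$
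Hence, for $g\in Q$,
$$\int\|f_{vg}-f_v\|_2^2\,d\mu=\|\pi(g)P^\tau\xi-P^\tau\xi\|^2\le4q/\tau.\tag{5}$$

Choose $t$ uniformly in $[\kappa/4,\kappa/2]$ and set $\mathcal L(v)=\{C:f_v(C)>t\}$. We have $\|f_v\|_2^2\le\max_Cf_v(C)\le1$, so (4) gives (2) for every $t$.

If $\mathcal L(vg)\ne\mathcal L(v)$, then $t$ lies between $f_v(C)$ and $f_{vg}(C)$ for a class $C$ on which one of these values exceeds $\kappa/4$. There are at most $8/\kappa$ such classes. So this event has probability at most $32\kappa^{-2}\|f_{vg}-f_v\|_2$. Integrate over $v$, sum over $Q$, and apply (5) with Cauchy–Schwarz. It follows that some $t$ satisfies (3).

**Step 2: lists at almost all points.** Choose an integer $r$, and then $\eta>0$, such that
$$\frac{4r(r+1)\eta}{\kappa}+|S|\left(r\eta+(1-\kappa/2)^r+\frac{4\eta}\kappa\right)\le\varepsilon.\tag{6}$$
Choose $M$ with $\sigma_{1,1}(M)\le\eta$, and a set $Q_0\subseteq G$ of size $M$ containing 1. Put
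$$m=\lceil4/\eta^2\rceil,\qquad q=|S|+M+m,\qquad T=rT_0(q,\eta,\kappa).$$

For every Borel set $U$ there are $h_1,\dots,h_m\in G$ with
$$\Big\|\frac1m\sum_j\mathbf 1_{Uh_j}-\mu(U)\Big\|_{L^2}\le\eta.\tag{7}$$
Indeed, the vector of least norm in the closed convex hull of the translates of $\mathbf 1_U$ is invariant. By ergodicity it is the constant $\mu(U)$. Take a convex combination of translates within $\eta/2$ of this constant, and sample $m$ translates independently according to its weights. The expected squared distance of their average from the combination is at most $1/m\le\eta^2/4$. This proves (7).

Start with $U_0=X$. For $i=1,\dots,r$, choose $h_1,\dots,h_m$ satisfying (7) for $U_{i-1}$. Apply Step 1 to $Q=S\cup Q_0\cup\{h_1,\dots,h_m\}$, obtaining $F_i$ and $\mathcal L_i$. Put
$$V_i=\{v:\mathcal L_i(v)\ne\emptyset\},\qquad U_i=U_{i-1}\setminus V_i.$$
By (3), $\mu(V_i\triangle V_ih_j)\le\eta$ for each $j$. Together with (7) and (2), this gives
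$$\mu(V_i\cap U_{i-1})\ge\frac1m\sum_j\mu(V_i\cap U_{i-1}h_j)-\eta\ge\frac\kappa2\mu(U_{i-1})-2\eta.$$
Therefore $\mu(U_r)\le(1-\kappa/2)^r+4\eta/\kappa$.

Let $F=\bigcup_iF_i$, so that $|F|\le T$. Let $\mathcal L(v)$ now be the set of $\mathcal S_F$-classes that contain a member of some $\mathcal L_i(v)$. This list has at most $4r/\kappa$ members, and it is nonempty exactly when $v\notin U_r$. Outside a set $Z$ of measure at most $r\eta$, we have $\mathcal L(vg)=\mathcal L(v)$ for all $g\in S\cup Q_0$.

**Step 3: the graphing.** By Lemma 3.1(a), some set $W$ of measure at most $\eta$ meets every $vQ_0$. Add the following edges:

- from each $v\notin U_r$, one edge to some class in $\mathcal L(v)$;
- from each $v\in W\cup Z$, one edge to every class in $\mathcal L(v)$;
- from each $v\in Z\cup U_r$, the edges to $vs$ for all $s\in S$.

An enumeration of $G$ makes these choices Borel. By (6), the total cost is at most $1+\varepsilon$.

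For every $v$, the classes in $\mathcal L(v)$ are now connected to each other. For $v\in Z$ this is immediate. For $v\notin Z$, some point of $W\cap vQ_0$ has the same list as $v$.

If $v\notin Z\cup U_r$ and $s\in S$, then $v$ and $vs$ have the same nonempty list, and both are attached to it. So they are connected. All other points $v$ are joined to $vs$ directly. Hence $\mathcal R_G$ is generated. $\square$

### 6.2. Disjoint routes for all labels

We use two classical facts; see [Ne] and [Ro].

- *Neumann's lemma:* a group is not a finite union of cosets of subgroups of infinite index.
- *Dietzmann's lemma:* a finite conjugation-invariant set of torsion elements generates a finite subgroup.

**Lemma 6.2.** *Let $G$ be infinite and finitely generated. For each $M$, some finite subset of $G$ cannot be covered by $M$ left cosets of subgroups of infinite index.*

*Proof.* Otherwise, for every $t$, the ball of radius $t$ is covered by such cosets $C_{t,1},\dots,C_{t,M}$. Pass to a subsequence along which their indicator functions converge pointwise. The limit sets $C_1,\dots,C_M$ cover $G$.

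If $c\in C_j$, then $c^{-1}C_{t,j}$ is eventually a subgroup of infinite index. So the limit $c^{-1}C_j$ is a subgroup. If it had finite index, it would be finitely generated, and hence contained in $c^{-1}C_{t,j}$ for large $t$. This is impossible. Thus every nonempty $C_j$ is a coset of a subgroup of infinite index, contradicting Neumann's lemma. $\square$

**Lemma 6.3.** *Let $G$ be an infinite finitely generated group of exponent $n$ whose finite subgroups have bounded order. For each $K$ there is a finite set $B\subseteq G$ with the following property. For every $x\in G$, there are $K$ pairwise disjoint routes from $x$ to 1 with the single label $x$. Each has at most $n$ marked and at most $n$ unmarked steps, and all unmarked increments lie in $B$.*

*Proof.* Let $\Delta$ be the normal subgroup of elements with finite conjugacy class. By Dietzmann's lemma it is locally finite, and hence finite by our hypothesis. Every element outside $\Delta$ has centralizer of infinite index.

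Take $B_0$ from Lemma 6.2 with $M=nK$, and put $B=B_0\Delta$. Given $x$, choose $a_1,\dots,a_K\in B_0$ successively so that $c_i=xa_i$ commutes with no element of $\bigcup_{j<i}\langle c_j\rangle\setminus\Delta$. This is possible because at most $nK$ cosets $x^{-1}C_G(z)$, with $z\notin\Delta$, must be avoided. It follows that
$$\langle c_i\rangle\cap\langle c_j\rangle\subseteq\Delta\qquad(i\ne j).$$

For $a=a_i$ and $c=c_i$, let $e\le n$ be the order of $c$ modulo $\Delta$. Take the route
$$x,\ c,\ cx,\ c^2,\ c^2x,\ \dots,\ c^{e-1},\ c^{e-1}x,\ 1,$$
and mark the steps from $c^j$ to $c^jx$ for $1\le j<e$. When $e=1$, the route is $x,1$ and has no marks; such a route may occur more than once in the family.

Every unmarked increment equals $a$, except the last, which is $ac^{-e}\in B$. The marks are based at elements of $\langle c\rangle\setminus\Delta$, so the $K$ routes are disjoint. $\square$

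### 6.3. Conclusion

We use two published theorems about countably infinite groups.

- **Hutchcroft–Pete [HP].** A group with Kazhdan's property (T) has cost 1.
- **Connes–Weiss [CW]** (see also [BHV, §6.3]). A group without property (T) has a weakly mixing p.m.p. action on a space $(X_0,\mu_0)$ that is not strongly ergodic. That is, there are Borel sets $Y_t$ with $\mu_0(Y_t)\to\alpha\in(0,1)$ and $\mu_0(Y_t\triangle Y_tg)\to0$ for every $g$.

**Reduction.** By Theorem B, we may assume that $G$ is a torsion group whose finite subgroups have bounded order. Then $G$ has finite exponent and is not locally finite. Let $G_0$ be an infinite finitely generated subgroup.

Every free action of $G_0$ is a factor of the restriction to $G_0$ of a free action of $G$: take the co-induced action times a Bernoulli shift. Generating graphings pull back along factor maps between free actions. So Theorem B(1) gives $\operatorname{cost}(G)\le\operatorname{cost}(G_0)$.

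We may therefore assume that $G$ has exponent $n$ and a finite symmetric generating set $S$. By [HP], we may also assume that $G$ does not have property (T).

**The action.** Fix $0<\varepsilon<1$, and take $X_0$ and $Y_t$ from the Connes–Weiss theorem. Replacing both by a Cartesian power, we may assume $0<\alpha<\varepsilon$. Taking the product with a Bernoulli shift, we may assume that the action is free. Both operations preserve weak mixing. Hence the diagonal action on
$$(X,\mu)=(X_0^n,\mu_0^n)$$
is free and ergodic.

**The parameters.** Make the following choices in order.

1. Put $\kappa=\frac12(\alpha/2)^n$.
2. Take $T=T(\kappa,\varepsilon,|S|)$ from Lemma 6.1.
3. Choose $K$ with $T\,\sigma_{1,n}(\kappa K)\le\varepsilon$.
4. Take $B$ from Lemma 6.3 for this $K$. Let $B'$ be a ball about 1 in the word metric that contains $B$.
5. Choose $t$ so large that $\mu_0(Y_t)\le\varepsilon$ and the set $Y'=\{v\in X_0:vB'\subseteq Y_t\}$ has measure at least $\alpha/2$.

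**A cheap relation.** Let $Y\subseteq X$ be the set of points with at least one coordinate in $Y_t$. The graphing $\Phi=\{(Y,s):s\in S\}$ has cost at most $n|S|\varepsilon$. Let $\mathcal S$ be the relation it generates.

Let $v=(v_1,\dots,v_n)\in X$ and $u\in G$. If $v_ju\in Y'$ for some $j$, then $vuB'\subseteq Y$. Consequently $(vu,vub)\in\mathcal S$ for every $b\in B$.

Fix any $x\in G$ and one of its $K$ routes from Lemma 6.3. Let the $j$-th unmarked step start at $u_j$. The route is open at $v$ whenever $v_ju_j\in Y'$ for every $j$. These are at most $n$ conditions on distinct coordinates. So the route is open on a set of measure at least $(\alpha/2)^n=2\kappa$.

Let $E_x$ be the set of points at which at least $\kappa K$ of the $K$ routes are open. The proportion of open routes has mean at least $2\kappa$ and at most $\kappa+\mu(E_x)$. Therefore
$$\mu(E_x)\ge\kappa\qquad\text{for every }x\in G.$$

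**The generating graphing.** Lemma 6.1 gives a set $F$ with $|F|\le T$ and a graphing $\Theta$ of cost at most $1+\varepsilon$, such that $\Theta$ and $\{(E_x,x):x\in F\}$ generate $\mathcal R_G$.

For each $x\in F$, Lemma 3.1(b) gives a graphing $\Psi_x$ of cost at most $\varepsilon/T$ which, together with $\mathcal S$, connects $v$ to $vx$ for all $v\in E_x$. Hence
$$\Phi\cup\Theta\cup\bigcup_{x\in F}\Psi_x$$
generates $\mathcal R_G$. Its cost is at most $1+(n|S|+2)\varepsilon$. Since $\varepsilon$ was arbitrary, $\operatorname{cost}(G)=1$. $\square$

## References

[AN] M. Abért and N. Nikolov, *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, J. Eur. Math. Soc. 14 (2012).

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

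[CW] A. Connes and B. Weiss, *Property T and asymptotically invariant sequences*, Israel J. Math. 37 (1980).

[DS] M. Donoso-Echenique and E. Silva, *Free Burnside groups of large odd exponent have cost 1*, arXiv:2608.20472.

[FK] C. Feldkamp and S. Kionke, *On upper bounds for the first ℓ²-Betti number*, arXiv:2202.01688.

[G1] D. Gaboriau, *Coût des relations d'équivalence et des groupes*, Invent. Math. 139 (2000).

[G2] D. Gaboriau, *Invariants ℓ² de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).

[HP] T. Hutchcroft and G. Pete, *Kazhdan groups have cost 1*, Invent. Math. 221 (2020).

[KOTVW] S. Kionke, N. Otmen, T. Toti, M. Vannacci and T. Weigel, *On probabilistic identities and coset identities in pro-p groups*, arXiv:2507.19086.

[KST] A. Kechris, S. Solecki and S. Todorcevic, *Borel chromatic numbers*, Adv. Math. 141 (1999).

[Ne] B. H. Neumann, *Groups covered by permutable subsets*, J. London Math. Soc. 29 (1954).

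[Ni] N. Nikolov, *On profinite groups with positive rank gradient*, arXiv:2104.09094.

[Ro] D. J. S. Robinson, *A Course in the Theory of Groups*, 2nd ed., Springer, 1996, §14.5.

[Sh] M. Shusterman, *Free subgroups of finitely generated free profinite groups*, arXiv preprint, January 2015.
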